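\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\W}{\mathbf W}
\newcommand{\kk}{\mathbf k}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[The Yamabe equation in a wedge]{Liouville theorem for the Yamabe equation\\ in a wedge with constant mean curvature faces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the conformal metrics on a convex wedge of $\R^n$, $n\ge3$, that have constant positive scalar curvature and constant mean curvature on each face. The mean curvatures are arbitrary, and nothing is assumed at infinity. Every such metric is a piece of a round sphere. The theorem extends to convex cones and to the scalar-flat case when one face has positive mean curvature. In negative curvature we find the sharp threshold for existence of a solution of finite volume, and we classify all solutions in a wedge outside an explicit exceptional set of mean curvatures. As an application we determine the extremals of a sharp Sobolev trace inequality with corners.
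\end{abstract}

\maketitle

\section{Introduction}

The classification of conformally flat metrics of constant scalar curvature begins with Obata \cite{Ob}, who proved that on the sphere they are all round. Gidas, Ni and Nirenberg \cite{GNN} treated $\R^n$ under a decay assumption, which Caffarelli, Gidas and Spruck \cite{CGS} removed. This Liouville theorem identifies the blow-up profiles in the Yamabe problem, and for that use it matters that no bound at infinity is required.

At a boundary point the model problem is posed in a half-space, with constant mean curvature on the boundary. Escobar \cite{Es} solved it for solutions that extend to the ball. Li and Zhu \cite{LZ} and Chipot, Shafrir and Fila \cite{CSF} solved it without assumptions at infinity; see also \cite{LZh}. Their theorems underlie the compactness theory for the boundary Yamabe problem \cite{HL}.

The objective of this paper is the Liouville theorem at a corner. Let $n\ge3$, let $\cC\subset\R^n$ be an open convex cone with vertex at the origin, and let $N$ be its outward unit normal. Set
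\[
a=\frac{n-2}2,\qquad p=\frac{n+2}{n-2},\qquad q=\frac n{n-2},\qquad 2^*=\frac{2n}{n-2}.
\]
The metric $u^{4/(n-2)}|dx|^2$ has scalar curvature $n(n-1)\kappa$ and normalized boundary mean curvature $h$ exactly when
\begin{equation}\label{eq:Y}
\begin{cases}
-\Delta u=\frac{n(n-2)}4\,\kappa\,u^{p}&\text{in }\cC,\\
\p_Nu=a\,h\,u^{q}&\text{on }\p\cC.
\end{cases}
\end{equation}
Here $\kappa$ is a real constant. By a \emph{solution} we mean a weak solution $u\ge0$, $u\not\equiv0$, that belongs to $H^1(\cC\cap B_R)$ for every $R$. Its \emph{volume} is $\int_\cC u^{2^*}$.

For $h=0$, the solutions of finite energy in a convex cone were classified by Lions, Pacella and Tricarico \cite{LPT}. Ciraolo, Figalli and Roncoroni \cite{CFR} extended this to anisotropic $p$-Laplacians. To our knowledge the case of corners with $h\not\equiv0$ has remained open, even for two faces. The half-space proofs move spheres centered at every boundary point. In a cone, the only admissible centers are the points at which it has a vertex, and there may be just one.

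By a \emph{wedge} we mean a cone
\[
\W=\{x\in\R^n:\ \langle x,N_i\rangle<0,\ i=1,\dots,L\},
\]
where $N_1,\dots,N_L$ are linearly independent unit vectors. The dihedral angles are arbitrary in $(0,\pi)$. We prescribe a constant $h=h_i$ on the $i$-th face. Let $\kk_0$ be the unique vector in the span of the $N_i$ with
\begin{equation}\label{eq:k0}
\langle\kk_0,N_i\rangle=h_i,\qquad i=1,\dots,L.
\end{equation}

\begin{theorem}\label{thm:wedge}
Let $\W$ be a wedge and $h_1,\dots,h_L\in\R$. Assume either that $\kappa>0$, or that $\kappa=0$ and $h_i>0$ for some $i$. Then the solutions of \eqref{eq:Y} in $\W$ are exactly the functions
\[
u(x)=\left(\frac{2\ell}{|x-\ell\kk_0-z|^2+\kappa\ell^2}\right)^{\frac{n-2}2},
\]
where $\ell>0$ and $\langle z,N_i\rangle=0$ for all $i$.
\end{theorem}

This is a special case of a theorem on arbitrary convex cones. From now on we fix $\kk\in\R^n$ and assume that
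\begin{equation}\label{eq:h}
h=\langle\kk,N\rangle\quad\text{on }\p\cC .
\end{equation}
Besides all face-wise constants on a wedge, this covers every constant $h$ on a circular cone. Put
\[
d=\dist(\kk,\cC),\qquad \cC_0=\{z\in\R^n:\ \cC+z=\cC\}.
\]
If $d^2+\kappa>0$, the functions
\begin{equation}\label{eq:bubble}
U_{\ell,z}(x)=\left(\frac{2\ell}{|x-\ell\kk-z|^2+\kappa\ell^2}\right)^{\frac{n-2}2},\qquad \ell>0,\quad z\in\cC_0,
\end{equation}
are smooth and positive on $\overline\cC$ and solve \eqref{eq:Y}. We call them \emph{bubbles}. Their metrics have constant sectional curvature $\kappa$.

\begin{theorem}\label{thm:cone}
Let $\cC$ be an open convex cone and let $h$ be given by \eqref{eq:h}.
\begin{itemize}
\item[(i)] If $\kappa\ge0$ and $d^2+\kappa>0$, every solution of \eqref{eq:Y} is a bubble.
\item[(ii)] For any $\kappa\in\R$, a solution of finite volume exists if and only if $d^2+\kappa>0$, and every such solution is a bubble.
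\item[(iii)] If $d^2+\kappa<0$, there is no solution.
\end{itemize}
\end{theorem}

In the second part of the paper we remove the volume assumption when $\kappa<0$ and the cone is a wedge. For $I\subset\{1,\dots,L\}$, let $\W_I=\{x:\langle x,N_i\rangle<0,\ i\in I\}$.

\begin{theorem}\label{thm:neg}
Let $\kappa<0$, let $\W$ be a wedge, and take $\kk=\kk_0$. Assume that
\begin{equation}\label{eq:generic}
\dist(\kk_0,\W_I)^2+\kappa\ne0\qquad\text{for every }I\subsetneq\{1,\dots,L\}.
\end{equation}
If $d^2+\kappa>0$, the solutions of \eqref{eq:Y} are exactly the bubbles. If $d^2+\kappa=0$, they are exactly the functions $(b-\langle\kk_0,x\rangle)^{-a}$ with $b>0$. If $d^2+\kappa<0$, there are none.
\end{theorem}

For two faces and $\kappa=-1$, condition \eqref{eq:generic} just says that $h_1\ne1$ and $h_2\ne1$.

As an application we obtain a sharp inequality together with its extremals. Let $D^{1,2}(\cC)$ be the space of $u\in L^{2^*}(\cC)$ with $\n u\in L^2(\cC)$, and set
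\[
Q(u)=\int_\cC|\n u|^2-\frac{(n-2)^2}{2(n-1)}\int_{\p\cC}h\,|u|^{q+1}.
\]

\begin{theorem}\label{thm:sob}
Let $\cC$ and $h$ be as in Theorem \ref{thm:cone}. For each $V>0$ there is a unique $\kappa>-d^2$ for which the bubbles \eqref{eq:bubble} have volume $V$. With this $\kappa$,
\[
Q(u)\ge Q(U_{1,0})\qquad\text{for all }u\in D^{1,2}(\cC)\text{ with }\int_\cC|u|^{2^*}=V .
\]
Equality holds if and only if $u=\pm U_{\ell,z}$ for some $\ell>0$ and $z\in\cC_0$.
\end{theorem}

The proof of Theorem \ref{thm:cone} has two steps. First, spheres centered at the vertex alone show that a solution is either invariant under an inversion or monotone under dilations. A monotone solution is stable, and we rule this out when $\kappa\ge0$ and $d^2+\kappa>0$. Second, for $v=u^{-2/(n-2)}$ the boundary condition says that the field $\n v+\kk$ is tangent to $\p\cC$. We run Obata's argument with this field in place of $\n v$. Convexity then gives a sign to the whole boundary contribution, including that of the edges.

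The vector \eqref{eq:k0} is the one used by Jia, Wang, Xia and Zhang \cite{JWXZ} to make the shifted normal of a capillary hypersurface tangent to all faces of a wedge. The flat Obata identity and the approximation of a convex cone by smooth domains are as in \cite{CFR}. The use of stability against cut-off multiples of the solution follows Farina \cite{Fa}. The inequality in Theorem \ref{thm:sob} comes from the transport method of \cite{CNV}, with the translation used in \cite{MV,Na}. Trace inequalities on convex cones with the weight $\langle\kk,N\rangle$ appear in Zugmeyer \cite{Zu}.

\begin{remark}\
\begin{itemize}
\item[(i)] Convexity is needed already for $h=0$; see \cite{CP}.
\item[(ii)] Theorem \ref{thm:cone}(i) fails when $d^2+\kappa=0$. On the half-space $\{x_n>0\}$, with $\kappa=0$ and $h<0$, the function $1+a|h|x_n$ is a solution and its metric is not flat.
\item[(iii)] If the facet normals of a polyhedral cone are linearly dependent, the constants $h_i$ need not have the form \eqref{eq:h}. In that case no function $c(|x-x_0|^2+b)^{-a}$ satisfies the boundary condition, and we do not classify the solutions. For $\kappa<0$ and $d^2+\kappa\ge0$, we also leave open the solutions of infinite volume outside the setting of Theorem \ref{thm:neg}.
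\end{itemize}
\end{remark}

The paper is organized as follows. Section \ref{sec:prelim} contains the regularity statements that we need. Section \ref{sec:infinity} describes solutions at infinity. Theorems \ref{thm:wedge} and \ref{thm:cone} are proved in Section \ref{sec:cone}, Theorem \ref{thm:neg} in Section \ref{sec:neg}, and Theorem \ref{thm:sob} in Section \ref{sec:sob}.

\section{Notations and Preliminaries}\label{sec:prelim}

We write $\gamma=n(n-2)\kappa/4$. Local function spaces on $\overline\cC$ refer to the sets $\cC\cap B_R$. Test functions have bounded support and need not vanish on $\p\cC$. The weak form of \eqref{eq:Y} is
\begin{equation}\label{eq:weak}
\int_\cC\langle\n u,\n\varphi\rangle=\gamma\int_\cC u^p\varphi+a\int_{\p\cC}h\,u^q\varphi .
\end{equation}
By \eqref{eq:h} and the divergence theorem,
\begin{equation}\label{eq:shift}
\int_{\p\cC}h\,\varphi=\int_\cC\langle\kk,\n\varphi\rangle .
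\end{equation}
The problem is invariant under $u\mapsto R^au(R\,\cdot)$ and under translations by $\cC_0$. We allow $\cC=\R^n$.

\begin{lemma}\label{lem:reg}\
\begin{itemize}
\item[(i)] A solution is continuous and positive on $\overline\cC$, and smooth in $\cC$.
\item[(ii)] If $0\le u\le M$ satisfies \eqref{eq:weak} in $B_{2r}(x_0)$, then its $C^{0,\alpha}$ and $H^1$ norms on $\cC\cap B_r(x_0)$ are bounded in terms of $M,r,\kappa,\kk$ and $\cC$, for some $\alpha>0$.
\item[(iii)] There are constants $K,C$, depending only on $\cC$, with the following property. Let $x_0\in\p\cC$ and $u\ge0$, and suppose that $\int_\cC\langle\n u,\n\varphi\rangle\ge0$ for all $\varphi\ge0$ supported in $B_{Kr}(x_0)$. Then
\[
r^{-n}\int_{\cC\cap B_r(x_0)}u\le C\inf_{\cC\cap B_r(x_0)}u .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Put $\beta=au^{q-1}\kk\in L^n_\loc$ and $V=\gamma u^{p-1}\in L^{n/2}_\loc$. By \eqref{eq:shift}, equation \eqref{eq:weak} becomes
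\[
\int_\cC\langle\n u-u\beta,\n\varphi\rangle=\int_\cC\big(Vu+q\langle\beta,\n u\rangle\big)\varphi .
\]
Unless $\cC=\R^n$, the cone is the epigraph of a Lipschitz function. Flatten it and reflect $u$ evenly. The result is a linear, uniformly elliptic equation in divergence form on $\R^n$.

The iteration of Trudinger and Brezis--Kato \cite{Tr,BK} gives $u\in L^s_\loc$ for every $s<\infty$. The coefficients are then subcritical, and Moser's iteration gives $u\in L^\infty_\loc$. With bounded coefficients, the statements are the H\"older, Caccioppoli, Harnack and weak Harnack estimates of \cite[Chapter 8]{GT}.
\end{proof}

We use the following theorem of Geng and Shen \cite{GS}. If $\Omega$ is a bounded convex domain, $1<r<\infty$ and $F\in L^r(\Omega;\R^n)$, then there is $f\in W^{1,r}(\Omega)$ with $\int_\Omega\langle\n f-F,\n\varphi\rangle=0$ for all $\varphi\in W^{1,r'}(\Omega)$.

\begin{lemma}\label{lem:Ls}
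A solution satisfies $\n u\in L^s_\loc(\overline\cC)$ for every $s<\infty$.
\end{lemma}

\begin{proof}
Suppose that $\n u\in L^s_\loc$ for some $s\ge2$. Let $\chi\in C_c^\infty(B_R)$ and $\Omega=\cC\cap B_R$. Then
\[
\int_\Omega\langle\n(\chi u),\n\varphi\rangle=\int_\Omega u\langle\n\chi,\n\varphi\rangle+\int_\Omega\big(\gamma\chi u^p-\langle\n u,\n\chi\rangle\big)\varphi+a\int_{\p\cC}h\chi u^q\varphi .
\]
Since $u$ is locally bounded, the right side is a bounded functional on $W^{1,r'}(\Omega)$ for each finite $r\ge2$ with $1/r\ge1/s-1/n$. It vanishes on constants, so it equals $\int_\Omega\langle F,\n\varphi\rangle$ for some $F\in L^r$. The theorem just quoted and uniqueness in $H^1$ give $\chi u\in W^{1,r}(\Omega)$. Finitely many iterations prove the lemma.
\end{proof}

The next lemma is a weighted form of Grisvard's inequality \cite[Chapter 3]{Gr}. It requires no smoothness of $\p\cC$.

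\begin{lemma}\label{lem:reilly}
Let $f\in H^1_\loc(\overline\cC)$ and $g\in L^2_\loc(\overline\cC)$ satisfy $\int_\cC\langle\n f,\n\varphi\rangle=-\int_\cC g\varphi$ for all test functions $\varphi$. Then $f\in H^2_\loc(\overline\cC)$, and for every compactly supported Lipschitz function $\psi\ge0$ on $\R^n$,
\begin{equation}\label{eq:reilly}
\int_\cC\psi\big((\Delta f)^2-|\n^2f|^2\big)+\int_\cC\big\langle\n\psi,\ \Delta f\,\n f-\n^2f\,\n f\big\rangle\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
On a smooth bounded convex domain, and for smooth $f$ with $\p_Nf=0$, the left side of \eqref{eq:reilly} equals the boundary integral of $\psi\,\mathrm{II}(\n f,\n f)$, which is nonnegative. By approximation, the inequality holds on such a domain for all $H^2$ solutions of the Neumann problem.

Let $\chi\in C_c^\infty(B_R)$ be radial and equal to $1$ near the support of $\psi$. Since $\cC$ is a cone, $\langle\n\chi,N\rangle=0$ on $\p\cC$. Hence $F=\chi f$ solves a Neumann problem $-\Delta F+F=G\in L^2$ on the convex domain $\Omega=\cC\cap B_R$.

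Choose smooth bounded convex domains $\Omega_j\supset\Omega$ with $|\Omega_j\setminus\Omega|\to0$. Let $F_j$ solve the Neumann problem $-\Delta F_j+F_j=G\mathbf 1_\Omega$ on $\Omega_j$. The energy identity and the smooth case with $\psi=1$ bound $F_j$ in $H^2(\Omega_j)$. Every weak limit on $\Omega$ solves the same problem as $F$. Thus $F_j\to F$ weakly in $H^2(\Omega)$ and strongly in $H^1(\Omega)$. Moreover,
\[
\|F_j\|^2_{H^1(\Omega_j)}=\int_\Omega GF_j\longrightarrow\|F\|_{H^1(\Omega)}^2 .
\]
Therefore $\|F_j\|_{H^1(\Omega_j\setminus\Omega)}\to0$, and $\mathbf 1_{\Omega_j}\Delta F_j\to\mathbf 1_\Omega\Delta F$ in $L^2$.

Now write \eqref{eq:reilly} for $F_j$ on $\Omega_j$ and let $j\to\infty$. The term $\int\psi|\n^2F_j|^2$ is lower semicontinuous, and all other terms converge.
\end{proof}

Finally, let $u$ be a solution and define
\begin{equation}\label{eq:v}
v=u^{-1/a},\qquad X=\n v+\kk,\qquad P=\frac{|\n v|^2+\kappa}{2v}.
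\end{equation}
Testing \eqref{eq:weak} with $u^{-q}\varphi$ and using \eqref{eq:shift} gives
\begin{equation}\label{eq:weakv}
\int_\cC\langle X,\n\varphi\rangle=-n\int_\cC P\varphi .
\end{equation}
That is, $\Delta v=nP$ in $\cC$ and $\langle X,N\rangle=0$ on $\p\cC$. By Lemma \ref{lem:Ls}, $X$ and $P$ belong to every $L^s_\loc(\overline\cC)$. So \eqref{eq:weakv} holds for all $\varphi\in W^{1,r}$ with bounded support, for any $r>1$.

\section{Solutions at Infinity}\label{sec:infinity}

Let $\omega=\cC\cap\mathbb S^{n-1}$, a connected Lipschitz domain, and let $Z=\R\times\omega$. For a solution $u$, put $w(t,\theta)=e^{at}u(e^t\theta)$. Since $h$ is homogeneous of degree zero,
\begin{equation}\label{eq:cyl}
\int_Z\big(\langle\n w,\n\varphi\rangle+a^2w\varphi\big)=\gamma\int_Zw^p\varphi+a\int_{\p Z}h\,w^q\varphi .
\end{equation}
On each half-cylinder $\{t<\Lambda\}$ we have $w\in H^1$ and $w\le C_\Lambda e^{at}$. The volume of $u$ is $\int_Zw^{2^*}$. The Sobolev inequality $\|\varphi\|_{L^{2^*}(Z)}\le C\|\varphi\|_{H^1(Z)}$ holds on $Z$.

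\begin{proposition}\label{prop:dich}
Every solution satisfies one of the following alternatives.
\begin{itemize}
\item[(a)] $w$ is even in $t$ about some value. Then $\n u\in L^2(\cC)$, and $v/(1+|x|)^2$ lies between two positive constants.
\item[(b)] $w$ is nondecreasing in $t$, that is, $\langle x,\n u\rangle+au\ge0$. Then $u$ has infinite volume.
\end{itemize}
\end{proposition}

\begin{proof}
Let $w_\lambda(t,\theta)=w(2\lambda-t,\theta)$. Define $\zeta_\lambda=(w-w_\lambda)_+$ for $t<\lambda$ and $\zeta_\lambda=0$ for $t\ge\lambda$. Fix $\Lambda$ and take $\lambda\le\Lambda$. Where $\zeta_\lambda>0$ we have $w_\lambda<w\le Ce^{at}$, so
\[
|w^p-w_\lambda^p|\le Ce^{2t}\zeta_\lambda,\qquad |w^q-w_\lambda^q|\le Ce^{t}\zeta_\lambda .
\]
Test the difference of the equations for $w$ and $w_\lambda$ with $\zeta_\lambda\eta(t)^2$, and let the cut-off $\eta$ tend to $1$. This is justified because $\zeta_\lambda\le Ce^{at}$. We find that $\zeta_\lambda\in H^1(Z)$ and
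\[
\|\zeta_\lambda\|_{H^1}^2\le C\int_Ze^{2t}\zeta_\lambda^2+C\int_{\p Z}e^t\zeta_\lambda^2 .
\]
On each slice apply the trace inequality $\int_{\p\omega}f^2\le C\int_\omega(|f||\n f|+f^2)$, and absorb the gradient term. The H\"older and Sobolev inequalities then give
\[
\|\zeta_\lambda\|_{H^1}^2\le C\int_Ze^t\zeta_\lambda^2\le C\,m(\lambda)^{2/n}\|\zeta_\lambda\|_{H^1}^2,\qquad m(\lambda)=\int_{\{\zeta_\lambda>0\}}e^{nt/2},
\]
with $C$ depending on $\Lambda$ but not on $\lambda$. Thus $\zeta_\lambda\equiv0$ whenever $m(\lambda)$ is small enough. This is the case for all sufficiently negative $\lambda$.

Let $\bar\lambda$ be the supremum of those $\lambda$ for which $\zeta_\mu\equiv0$ for every $\mu\le\lambda$. If $\bar\lambda=\infty$, then $w$ is nondecreasing and (b) holds.

Otherwise $w_{\bar\lambda}\ge w$ on $(-\infty,\bar\lambda)\times\omega$. By the interior strong maximum principle, the inequality is either strict everywhere in this open set or an identity. If it were strict, dominated convergence would give $m(\lambda)\to0$ as $\lambda\downarrow\bar\lambda$, contrary to the definition of $\bar\lambda$. So $w=w_{\bar\lambda}$. In particular $w\in H^1(Z)$, and $\n u\in L^2(\cC)$. With $\rho=e^{\bar\lambda}$, the symmetry reads
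\[
u(x)=(\rho/|x|)^{n-2}\,u(\rho^2x/|x|^2).
\]
The bounds on $v$ follow, since $u$ is continuous and positive on $\overline{\cC\cap B_\rho}$.
\end{proof}

\begin{lemma}\label{lem:stable}
In case {\rm(b)}, every bounded $\varphi\in H^1(Z)$ with bounded support satisfies
\begin{equation}\label{eq:stable}
\int_Z\big(|\n\varphi|^2+a^2\varphi^2\big)\ge p\gamma\int_Zw^{p-1}\varphi^2+qa\int_{\p Z}h\,w^{q-1}\varphi^2 .
\end{equation}
\end{lemma}

\begin{proof}
For $s>0$ let $\psi=w(\cdot+s,\cdot)-w\ge0$. It is not identically zero, because $w>0$ and $w\to0$ as $t\to-\infty$. It is a weak solution of
\[
-\Delta\psi+a^2\psi=V_s\psi\ \text{ in }Z,\qquad \p_N\psi=b_s\psi\ \text{ on }\p Z,
\]
where $V_s\to p\gamma w^{p-1}$ and $b_s\to qahw^{q-1}$ uniformly on bounded sets as $s\to0$. The strong maximum principle gives $\psi>0$ in $Z$. Testing with $\varphi^2/(\psi+\varepsilon)$ yields
\[
\int_Z|\n\varphi|^2-\int_Z\big|\n\varphi-\varphi\n\log(\psi+\varepsilon)\big|^2
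=\int_Z(V_s-a^2)\frac{\psi\varphi^2}{\psi+\varepsilon}+\int_{\p Z}b_s\frac{\psi\varphi^2}{\psi+\varepsilon}.
\]
The right side is bounded as $\varepsilon\to0$. By Poincar\'e's inequality, $\log(\psi+\varepsilon)$ is therefore bounded in $H^1$ on each finite cylinder. Its trace is then bounded in $L^2$, so $\psi>0$ almost everywhere on $\p Z$. Drop the second integral on the left, let $\varepsilon\to0$, and then let $s\to0$.
\end{proof}

\begin{proposition}\label{prop:nomono}
If $\kappa\ge0$ and $d^2+\kappa>0$, case {\rm(b)} does not occur.
\end{proposition}

\begin{proof}
Suppose that it does. Let $\chi=\chi(t)\in[0,1]$ equal $1$ on $[-R,R]$ and vanish outside $[-2R,2R]$, with $|\chi'|\le2/R$. Put $\eta=\chi^m$, where $m$ is large and fixed, and set
\begin{gather*}
D=\int_Z\big(|\n(w\eta)|^2+a^2w^2\eta^2\big),\qquad J=\int_Zw^2\eta'^2,\\
A=\gamma\int_Zw^{p+1}\eta^2\ge0,\qquad B=a\int_{\p Z}h\,w^{q+1}\eta^2 .
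\end{gather*}
Equation \eqref{eq:cyl} with $\varphi=w\eta^2$ gives $D-J=A+B$. Inequality \eqref{eq:stable} with $\varphi=w\eta$ gives $D\ge pA+qB$. Eliminating $B$, whose sign is unknown, we obtain
\begin{equation}\label{eq:key}
(p-q)A+(q-1)D\le qJ .
\end{equation}

\textbf{Case 1.} $\kappa>0$.

For $m\ge n/2$, H\"older's inequality gives $J\le CA^{(n-2)/n}\big(\int_Z|\chi'|^n\big)^{2/n}$. By \eqref{eq:key}, $A\le CR^{1-n}$. Letting $R\to\infty$ gives $w\equiv0$, a contradiction.

\textbf{Case 2.} $\kappa=0$ and $d>0$.

By Lemma \ref{lem:convex}(ii), $h>0$ on a set of positive measure. Choose $x_*\in\p\cC\setminus\{0\}$ with a unique supporting hyperplane and with $h(x_*)>0$. By convexity, the normals at nearby boundary points tend to $N(x_*)$. So, for small $r$, we have $0\notin\overline{B_{Kr}(x_*)}$ and $h\ge h_0>0$ on $\p\cC\cap B_{Kr}(x_*)$. Here $K\ge2$ is as in Lemma \ref{lem:reg}(iii).

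Let $u_T(x)=e^{aT}u(e^Tx)$, which corresponds to $w(\cdot+T,\cdot)$. Apply \eqref{eq:stable} to $u_T$, with a fixed cut-off supported in $B_{Kr}(x_*)$ and equal to $1$ on $B_r(x_*)$. This gives
\[
\inf_{\cC\cap B_r(x_*)}u_T\le C,
\]
with $C$ independent of $T$. Since $h\ge0$ near $x_*$, Lemma \ref{lem:reg}(iii) bounds the integral of $u_T$ over $\cC\cap B_r(x_*)$. As $u_T$ is harmonic, $u_T(y_*)\le C$ at a fixed point $y_*\in\cC$.

Let $\theta\in\omega$. The distance to $\p\cC$ is concave on $\cC$. Hence the segment from $y_*$ to $\theta$ is covered by a Harnack chain of at most $C(1+|\log\dist(\theta,\p\cC)|)$ balls. It follows that
\[
w(T,\theta)=u_T(\theta)\le C\dist(\theta,\p\cC)^{-M}
\]
for some $M$. So there is $\sigma\in(0,1)$ with $\sup_T\int_\omega w(T,\cdot)^\sigma<\infty$.

Define $s\in(0,1)$ by $\frac{2s}{2^*}+\frac{2(1-s)}\sigma=1$, and take $m\ge1/(1-s)$. Then $w^2\chi^{2m-2}\le(w\eta)^{2s}w^{2(1-s)}$. The H\"older and Sobolev inequalities give
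\[
J\le CR^{-2}\|w\eta\|_{L^{2^*}}^{2s}\Big(\int_{\{|t|<2R\}}w^\sigma\Big)^{2(1-s)/\sigma}\le CR^{-1}D^s\qquad(R\ge1).
\]
By \eqref{eq:key}, $D^{1-s}\le C/R$. Letting $R\to\infty$ again gives $w\equiv0$.
\end{proof}

\section{Liouville Theorem in a Convex Cone}\label{sec:cone}

Keep the notation \eqref{eq:v}, and let $E=\n^2v-P\,\mathrm{Id}$ be the trace-free Hessian of $v$. Differentiating the definition of $P$ gives
\begin{equation}\label{eq:dP}
\n P=\frac{E\n v}{v}.
\end{equation}

\begin{proposition}\label{prop:obata}
For every solution and every compactly supported Lipschitz function $\eta$,
\begin{equation}\label{eq:obata}
\int_\cC v^{1-n}|E|^2\eta^2\le4\int_\cC v^{1-n}|X|^2|\n\eta|^2 .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:weakv}, Lemma \ref{lem:reilly} applies to $f=v+\langle\kk,x\rangle$. Thus $v\in H^2_\loc(\overline\cC)$, and
\[
\n f=X,\qquad \Delta f=nP,\qquad \n^2f=E+P\,\mathrm{Id}.
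\]
Take $\psi=v^{1-n}\eta^2$. It belongs to $W^{1,s}(\cC)$ for every $s<\infty$, and so can be approximated in these spaces by nonnegative Lipschitz functions supported in a fixed ball. Since $X\in L^4_\loc$, inequality \eqref{eq:reilly} holds for $\psi$. It reads
\begin{equation}\label{eq:o1}
\int_\cC\psi|E|^2+\int_\cC E(X,\n\psi)\le(n-1)\int_\cC\big(nP^2\psi+P\langle X,\n\psi\rangle\big).
\end{equation}
By \eqref{eq:dP}, $P\psi\in W^{1,3/2}(\cC)$. Using it as a test function in \eqref{eq:weakv}, we get
\[
\int_\cC\big(nP^2\psi+P\langle X,\n\psi\rangle\big)=-\int_\cC\psi\langle X,\n P\rangle=-\int_\cC\frac\psi v\,E(X,\n v).
\]
Also $\n\psi+(n-1)\psi\n v/v=2v^{1-n}\eta\n\eta$. Hence \eqref{eq:o1} becomes
\[
\int_\cC v^{1-n}|E|^2\eta^2\le-2\int_\cC v^{1-n}\eta\,E(X,\n\eta).
\]
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
We first show that a solution in case (a) of Proposition \ref{prop:dich} is a bubble. Let $\eta$ be a standard cut-off between $B_R$ and $B_{2R}$. On this annulus $v$ is comparable to $R^2$. Moreover, $v^{1-n}|\n v|^2=a^{-2}v|\n u|^2$. The right side of \eqref{eq:obata} is therefore at most
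\[
C\int_{\cC\setminus B_R}|\n u|^2+CR^{-n},
\]
which tends to zero. Hence $E=0$, and $P$ is constant by \eqref{eq:dP}.

Since $v$ grows quadratically, $P=1/\ell$ for some $\ell>0$. The identity $2Pv=|\n v|^2+\kappa$ then gives
\[
v=\frac{|x-x_0|^2+\kappa\ell^2}{2\ell}
\]
for some $x_0\in\R^n$. On $\p\cC$ we have $\langle X,N\rangle=0$ and $\langle x,N\rangle=0$. Thus $\langle x_0-\ell\kk,N\rangle=0$ almost everywhere, and $z=x_0-\ell\kk$ belongs to $\cC_0$ by Lemma \ref{lem:convex}(ii). Finally,
\[
0<\min_{\overline\cC}v=\frac\ell2\,(d^2+\kappa).
\]
So $d^2+\kappa>0$ and $u=U_{\ell,z}$. Part (i) now follows from Proposition \ref{prop:nomono}. Part (ii) follows because bubbles have finite volume, while solutions in case (b) do not.

For (iii), let $\pi$ be the point of $\overline\cC$ nearest to $\kk$. Put $e=\kk-\pi$ and $Y=\n v+e$, so that $|e|=d$. Since $\langle\pi,N\rangle\le0$ on $\p\cC$, equation \eqref{eq:weakv} implies
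\[
\int_\cC\langle Y,\n\varphi\rangle+n\int_\cC P\varphi\ge0\qquad\text{for }\varphi\ge0 .
\]
Take $\varphi=v^{-n}\eta^2$ and use $|\n v|^2+\kappa-2\langle Y,\n v\rangle=d^2+\kappa-|Y|^2$. We obtain
\[
\frac n2\int_\cC v^{-n-1}\eta^2\big(|Y|^2-d^2-\kappa\big)\le2\int_\cC v^{-n}\eta\,|Y||\n\eta| .
\]
If $d^2+\kappa<0$, Young's inequality gives
\[
\int_\cC v^{-n-1}\eta^2\le C\int_\cC v^{1-n}|\n\eta|^2 .
\]
Let $\eta=\chi^{(n+1)/2}$, where $\chi$ is a standard cut-off between $B_R$ and $B_{2R}$. By H\"older's inequality,
\[
\int_\cC(\chi/v)^{n+1}\le C\int_\cC|\n\chi|^{n+1}\le \frac CR .
\]
This is impossible for large $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wedge}]
Take $\cC=\W$ and $\kk=\kk_0$. Then $\cC_0$ is the orthogonal complement of $N_1,\dots,N_L$. By \eqref{eq:k0}, $d>0$ exactly when some $h_i$ is positive. Theorem \ref{thm:cone}(i) applies in both cases.
\end{proof}

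\section{Negative Curvature in a Wedge}\label{sec:neg}

\begin{proof}[Proof of Theorem \ref{thm:neg}]
We argue by induction on $L$. For $L=0$ the wedge is $\R^n$, and there is no solution by Theorem \ref{thm:cone}(iii).

Let $L\ge1$. The distance from a vector to $\W_I$ depends only on its inner products with the $N_i$, $i\in I$. So the induction hypothesis and \eqref{eq:generic} show that, for every proper subset $I$, each solution on $\W_I$ is a bubble.

By Theorem \ref{thm:cone}(ii), we need only consider a solution $u$ of infinite volume. Write $x=x'+x''$, where $x'\in S=\operatorname{span}\{N_1,\dots,N_L\}$ and $x''\in S^\perp$. Proposition \ref{prop:dich}, applied to the translates of $u$, gives
\begin{equation}\label{eq:mono}
\langle x-z,\n u\rangle+au\ge0\qquad\text{in }\W,\text{ for every }z\in S^\perp .
\end{equation}
As $z$ is arbitrary, $u$ depends only on $x'$. Also $v/|x'|$ is nonincreasing along rays, so $v\le C|x'|$ for $|x'|\ge1$.

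\medskip
\textbf{Claim.} There is $c>0$ such that $v\ge c|x'|$ on $\overline\W$.
\medskip

We use a doubling argument as in \cite{PQS}. Suppose that $x_j\in\overline\W\cap S$ and $v(x_j)/|x_j|\to0$. Let $y_j$ maximize
\[
\frac{|x_j|/2-|x-x_j|}{v(x)}\qquad\text{over }x\in\overline\W\cap S,\quad|x-x_j|\le|x_j|/2 .
\]
Put $r_j=|x_j|/2-|y_j-x_j|$ and $\varepsilon_j=v(y_j)$. Then
\[
r_j/\varepsilon_j\to\infty,\qquad|y_j|\ge r_j,\qquad v\ge\varepsilon_j/2\ \text{ on }\overline\W\cap B_{r_j/2}(y_j).
\]

After passing to a subsequence, there is a set $I$ such that $\langle y_j,N_i\rangle/\varepsilon_j$ is bounded for $i\in I$ and tends to $-\infty$ for $i\notin I$. Choose a bounded sequence $z_j\in S$ with $\langle z_j,N_i\rangle=\langle y_j,N_i\rangle/\varepsilon_j$ for $i\in I$, and set $c_j=y_j-\varepsilon_jz_j$. Then $c_j\in S$, $\langle c_j,N_i\rangle=0$ for $i\in I$, and $|c_j|/\varepsilon_j\to\infty$. In particular, $I$ is a proper subset.

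Define $u_j(x)=\varepsilon_j^au(c_j+\varepsilon_jx)$. In any fixed ball and for large $j$, this function solves \eqref{eq:Y} on $\W_I$ and is at most $2^a$. Moreover $u_j(z_j)=1$. By Lemma \ref{lem:reg}(ii), a subsequence converges to a solution $u_\infty$ on $\W_I$. The convergence is locally uniform and weak in $H^1_\loc$ up to the boundary, and smooth in the interior. By induction, $u_\infty$ is a bubble.

We may assume that $c_j/|c_j|\to e$. Then $\W_I$ is invariant under translations along $e$. Inequality \eqref{eq:mono} with $z=0$ says that
\[
\langle c_j/\varepsilon_j+x,\n u_j\rangle+au_j\ge0 .
\]
Dividing by $|c_j|/\varepsilon_j$ and passing to the limit, we get $\langle e,\n u_\infty\rangle\ge0$. But a bubble is positive and tends to zero at both ends of every line in $\W_I$. This contradiction proves the Claim.

\medskip
For $R\ge2$, the functions $R^au(R\,\cdot)$ now lie between two fixed positive constants on $\{1/2<|x'|<4\}$. Lemma \ref{lem:reg}(ii) and scaling give
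\[
\int_{\W\cap S\cap\{R<|x'|<2R\}}|\n v|^2\,dx'\le CR^L .
\]
Apply \eqref{eq:obata} with $\eta=\chi(|x'|/R)\,\chi(|x''|/T)$, where $\chi$ is a fixed cut-off equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Divide by $T^{n-L}$ and let $T\to\infty$. We find
\[
\int_{\W\cap S\cap B_R}v^{1-n}|E|^2\,dx'\le CR^{L-n-1}\longrightarrow0 .
\]
Thus $E=0$ and $P$ is constant. Since $v$ grows at most linearly, $P=0$ and $v=b+\langle\xi,x\rangle$ with $\xi\in S$ and $|\xi|^2+\kappa=0$.

The boundary condition gives $\xi=-\kk_0$. Positivity of $v$ on $\overline\W$ gives $b>0$ and $\langle\kk_0,x\rangle\le0$ on $\W$. The latter implies $d=|\kk_0|$, so $d^2+\kappa=0$. Conversely, if $d^2+\kappa=0$, Lemma \ref{lem:wedge} shows that $(b-\langle\kk_0,x\rangle)^{-a}$ is a solution for every $b>0$.
\end{proof}

\section{Sharp Sobolev-Type Inequality}\label{sec:sob}

\begin{proof}[Proof of Theorem \ref{thm:sob}]
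All bubbles of curvature $\kappa$ have the same volume,
\[
V(\kappa)=\int_\cC\left(\frac2{|y-\kk|^2+\kappa}\right)^ndy .
\]
This function is continuous and strictly decreasing on $(-d^2,\infty)$, and tends to $0$ as $\kappa\to\infty$. Near the point $\pi\in\overline\cC$ closest to $\kk$ we have $|y-\kk|^2-d^2\le C|y-\pi|$. Since $\pi+\cC\subset\cC$, monotone convergence gives $V(\kappa)\to\infty$ as $\kappa\downarrow-d^2$. This determines $\kappa$. Write $U=U_{1,0}$.

By density and the trace inequality, it suffices to prove the inequality for $u\in C_c^\infty(\R^n)$. Let $F=|u|^{2^*}\mathbf 1_\cC$ and $G=c_RU^{2^*}\mathbf 1_{\cC\cap B_R}$, with $c_R$ chosen so that $\int G=V$. By the Brenier--McCann theorem (see \cite[Section 2]{CNV}), there is a convex function $\phi$ on $\R^n$ whose gradient takes values in $\overline{\cC\cap B_R}$ and transports $F$ to $G$. It satisfies $F=G(\n\phi)\det\n^2\phi$ almost everywhere on $\{F>0\}$, where $\n^2\phi$ is the pointwise Hessian. The arithmetic-geometric mean inequality gives
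\[
n\int G^{1-1/n}\le\int_\cC|u|^{q+1}\Delta\phi .
\]
The gradients of the mollifications $\phi_\varepsilon$ also lie in $\overline\cC$, so $\langle\n\phi_\varepsilon,N\rangle\le0$ on $\p\cC$. Integration by parts, Fatou's lemma and \eqref{eq:shift} yield
\[
n\int G^{1-1/n}\le-\int_\cC\langle\n|u|^{q+1},\n\phi\rangle
=-\int_\cC\langle\n|u|^{q+1},\n\phi-\kk\rangle-\int_{\p\cC}h|u|^{q+1}.
\]
Multiply by $\frac{2a}{q+1}=\frac{(n-2)^2}{2(n-1)}$ and use
\[
2a|u|^q|\n u|\,|\n\phi-\kk|\le|\n u|^2+a^2|u|^{2^*}|\n\phi-\kk|^2 .
\]
After transporting the last term and letting $R\to\infty$, we obtain
\[
Q(u)\ge\frac{2an}{q+1}\int_\cC U^{q+1}-a^2\int_\cC U^{2^*}|y-\kk|^2 .
\]
We have $\n U=-aU^q(y-\kk)$ and $n\int_\cC U^{q+1}=-\int_\cC\langle\n U^{q+1},y\rangle$. Together with \eqref{eq:shift}, these identities show that the right side equals $Q(U)$. By invariance, every $\pm U_{\ell,z}$ gives equality.

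Conversely, suppose that $u$ gives equality. Then $|u|$ is a minimizer, so it solves \eqref{eq:Y} with some Lagrange multiplier $\tilde\kappa\in\R$ in place of $\kappa$. By Theorem \ref{thm:cone}(ii), $|u|$ is a bubble of curvature $\tilde\kappa$. Its volume is $V$, so $\tilde\kappa=\kappa$. Finally, $|u|$ is locally bounded away from zero. Hence $u/|u|\in H^1_\loc(\cC)$ takes only the values $\pm1$ and is constant.
\end{proof}

\appendix
\section{Elementary Facts on Cones and Wedges}

\begin{lemma}\label{lem:convex}
Let $\cC$ be an open convex cone and $z\in\R^n$.
\begin{itemize}
\item[(i)] $\dist(z,\cC)=\max\langle z,e\rangle$, where the maximum is over the vectors $e$ with $|e|\le1$ and $\langle e,\cdot\rangle\le0$ on $\cC$.
\item[(ii)] If $\langle z,N\rangle\le0$ almost everywhere on $\p\cC$, then $z\in\overline\cC$. If $\langle z,N\rangle=0$ almost everywhere, then $z\in\cC_0$.
\end{itemize}
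\end{lemma}

\begin{proof}
Let $\pi$ be the point of $\overline\cC$ nearest to $z$. Then $z-\pi$ is orthogonal to $\pi$ and has nonpositive inner product with every point of $\cC$. Each admissible $e$ satisfies $\langle z,e\rangle\le\langle z-\pi,e\rangle\le|z-\pi|$. Equality holds for $e=(z-\pi)/|z-\pi|$, or for $e=0$ if $z=\pi$. This proves (i).

For (ii), the distributional derivative of $\mathbf 1_\cC$ in the direction $z$ is $-\langle z,N\rangle\,\mathcal H^{n-1}|_{\p\cC}$. If it is nonnegative, then $\cC+z\subset\overline\cC$, and so $z\in\overline\cC$. If it vanishes, $\cC$ is invariant under translation by $z$.
\end{proof}

\begin{lemma}\label{lem:wedge}
Assume \eqref{eq:generic} and $d^2+\kappa=0$. Then $|\kk_0|=d$ and $\langle\kk_0,x\rangle\le0$ on $\W$.
\end{lemma}

\begin{proof}
Let $\pi$ be the point of $\overline\W$ nearest to $\kk_0$; it lies in the span of the $N_i$. We can write $\kk_0-\pi=\sum_{i\in I}c_iN_i$, with $c_i>0$ and $\langle\pi,N_i\rangle=0$ for $i\in I$. Then $\pi$ is also the nearest point of $\overline{\W_I}$, so $\dist(\kk_0,\W_I)=d$. By \eqref{eq:generic}, $I=\{1,\dots,L\}$. Hence $\pi=0$, and both assertions follow.
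\end{proof}

For two faces with opening angle $\alpha$, Lemma \ref{lem:convex}(i) makes the threshold explicit. If $h_1+h_2\cos\alpha\ge0$ and $h_2+h_1\cos\alpha\ge0$, then
\[
d^2=\frac{h_1^2+h_2^2+2h_1h_2\cos\alpha}{\sin^2\alpha}.
\]
Otherwise $d=\max\{h_1,h_2,0\}$.

\end{document}
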